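\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Hyperbolic Deck Groups and Orbit Counting]{Hyperbolic Deck Groups, Orbit Counting, and the Perron-Frobenius Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37C35, 37D35, 37C30; Secondary 20F67, 37D40.}
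\keywords{Group extension; Perron-Frobenius operator; local limit theorem; hyperbolic group; closed geodesics.}

\begin{abstract}
We count orbit points and closed geodesics for the regular covers of a closed negatively curved manifold, other than the universal cover, whose deck group is non-elementary word hyperbolic. The two counting functions are asymptotic to constant multiples of $\e^{\delta t}t^{-3/2}$ and $\e^{\delta t}t^{-5/2}$. We deduce this from a local limit theorem for extensions of a Markov shift by a hyperbolic group, which extends Gou\"ezel's theorem on symmetric random walks. Self-adjointness is replaced by a resolvent estimate for the Perron-Frobenius operator. This estimate holds for every infinite group and needs symmetry only up to a bounded factor.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Margulis (\cite{Mar}) found the asymptotic number of closed geodesics on a closed negatively curved manifold, and of orbit points of its fundamental group. The same questions for an infinite regular cover have been studied since the 1980s. If the deck group is $\Z^d$, both counts up to length $t$ acquire a factor $t^{-d/2}$ (\cite{PhS,La2,KS,PS}). Katsuda (\cite{Kats}) has treated closed geodesics for nilpotent deck groups. If the deck group is not amenable, the exponential rate is known to drop (\cite{Bro,Sta,DS,CDS}), but the problem of finding the asymptotics has remained open. Apart from the trivial case of the universal cover, we know of no non-amenable cover in variable curvature for which even the order of magnitude has been determined.

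In this paper we solve the problem for all non-elementary word hyperbolic deck groups. Our starting point is Jaerisch's comparison (\cite{J1}) between the Perron-Frobenius operator of a group extension and convolution operators on the group.

Let $\widetilde M$ be a complete simply connected manifold of pinched negative curvature, let $\Gamma$ be a torsion-free convex cocompact group of isometries, and put $M:=\Gamma\backslash\widetilde M$. For a normal subgroup $N$ of $\Gamma$, let $\delta_N$ be its critical exponent. Let $\pi_N(t)$ be the number of oriented primitive closed geodesics of $M$ of length at most $t$ whose conjugacy class lies in $N$. Our main result is as follows.

\begin{thm}\label{thm:geo}
Let $N$ be a non-trivial normal subgroup of $\Gamma$ such that $\Gamma/N$ is non-elementary word hyperbolic. Suppose that the translation lengths of the elements of $N$ generate a dense subgroup of $\R$. Then, for each $o\in\widetilde M$, there are $c_o,c>0$ such that, as $t\to\infty$,
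\[
\#\{\gamma\in N:d(o,\gamma o)\le t\}\sim c_o\,\frac{\e^{\delta_Nt}}{t^{3/2}}
\qquad\text{and}\qquad
\pi_N(t)\sim c\,\frac{\e^{\delta_Nt}}{t^{5/2}}.
\]
\end{thm}

The hypothesis on translation lengths is automatic if $M$ is closed, if $M$ is a surface, or if the curvature is constant (see \cite{Dal}).

\begin{example}
The theorem applies to the kernel of every epimorphism from a closed surface group onto a non-abelian free group, for every negatively curved metric on the surface. Every closed negatively curved manifold has covers to which the theorem applies, since its fundamental group has proper non-elementary hyperbolic quotients (\cite{Ols}).
\end{example}

We derive Theorem \ref{thm:geo} from a result on group extended Markov systems. Let $\Sigma\subset I^{\N}$ be a topologically mixing Markov shift with finite alphabet $I$ and shift map $\sigma$. Let $\Psi:I\to G$ be a map into a group, extended multiplicatively to words, and put
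\[
X:=\Sigma\times G,\qquad T(\omega,x):=(\sigma\omega,x\Psi(\omega_1)).
\]
We always assume that $T$ is irreducible as a Markov shift with alphabet $I\times G$. Let $\varphi$ and $\tau>0$ be H\"older continuous functions on $\Sigma$, which we also regard as functions on $X$. The Perron-Frobenius operators
\[
\LL_sf(p):=\sum_{Tq=p}\e^{\varphi(q)-s\tau(q)}f(q),\qquad s\in\mathbb C,
\]
act on $\HH:=\ell^2(G,C(\Sigma))$ and on its H\"older analogue $\BB$ (see Section 2). Let $\delta$ be the real number for which $\LL_\delta$ has spectral radius one on $\HH$. Let $\Lambda$ be the closed subgroup of $\R$ generated by the ergodic sums $S_n\tau(q)$ with $T^nq=q$. For an admissible word $w$ with cylinder $[w]$, put $\varphi(w):=\sup_{[w]}S_{|w|}\varphi$ and $\tau(w):=\sup_{[w]}S_{|w|}\tau$.

\begin{defn}\label{def:sym}
The pair $(\varphi,\tau)$ is \emph{boundedly symmetric} if there is $C>0$ such that, for all $g\in G$ and all integers $k\ge0$,
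\[
\sum_{w:\ \Psi(w)=g,\ k\le\tau(w)<k+1}\e^{\varphi(w)}\le C\sum_{w:\ \Psi(w)=g^{-1},\ |\tau(w)-k|\le C}\e^{\varphi(w)}.
\]
\end{defn}

For $\tau=1$, this is the asymptotic symmetry of \cite{J1} with both error terms bounded. It does not require an involution of the alphabet.

\begin{thm}\label{thm:llt}
Let $G$ be non-elementary word hyperbolic and let $(\varphi,\tau)$ be boundedly symmetric. Let $p\in X$, and let $f\ge0$ be a non-zero continuous function on $X$ with compact support. Then there is $Q(f,p)>0$ with the following properties.
\begin{enumerate}
\item If $\tau=1$ and $\Lambda=\Z$, then $\LL_0^nf(p)\sim Q(f,p)\,\e^{\delta n}n^{-3/2}$ as $n\to\infty$.
\item If $\Lambda=\R$, then for each bounded interval $J$ of positive length, as $t\to\infty$,
\[
\sum_{n\ge0}\ \sum_{T^nq=p}\e^{S_n\varphi(q)}f(q)\,\1_{t+J}(S_n\tau(q))\sim Q(f,p)\,\frac{\e^{\delta t}}{t^{3/2}}\int_J\e^{\delta r}dr .
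\]
\end{enumerate}
\end{thm}

For a full shift and $\varphi(\omega)=\log\mu(\omega_1)$, assertion (1) gives the local limit theorem for a finitely supported, symmetric, aperiodic random walk $\mu$. That theorem is due to Lalley (\cite{La3}) for free groups, to Gou\"ezel and Lalley (\cite{GL}) for Fuchsian groups, and to Gou\"ezel (\cite{Gou}) in general. Ledrappier and Lim (\cite{LL}) proved its analogue for the heat kernel of a universal cover. For group extensions, the closest earlier work is that of Bispo and Stadlbauer (\cite{BS}), who proved Ancona inequalities and identified the Martin boundary.

In \cite{GL,Gou,LL}, the passage from the Green function to the local limit theorem uses the spectral theorem for a self-adjoint operator. The operator $\LL_s$ is not self-adjoint, and we use the following proposition instead. It does not involve hyperbolicity.

\begin{prop}\label{prop:res}
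Let $G$ be infinite and let $(\varphi,\tau)$ be boundedly symmetric. Then $1-\LL_s$ is invertible on $\BB$ for $\Re s>\delta$, and there are $C,\epsilon>0$ such that
\[
\|(1-\LL_s)^{-1}\|_{\BB}\le\frac{C}{|s-\delta|}\qquad\text{if }\Re s>\delta\text{ and }|s-\delta|<\epsilon .
\]
Moreover, $1-\LL_{\delta+i\beta}$ is invertible on $\BB$ for each real $\beta$ with $\beta\Lambda\not\subset2\pi\Z$.
\end{prop}

The proof uses the two main ideas of \cite{J1}. The first is that the Perron-Frobenius operator is controlled by its action on functions that are constant on fibres, where it is comparable to a convolution operator. The second is that approximate symmetry compares these convolution operators with their adjoints. In \cite{J1} these ideas identify an exponential rate. Here we apply them, with bounded errors, to orbit segments of length about $1/|s-\delta|$.

\begin{rem}
Lemmas \ref{lem:sphere}--\ref{lem:ancona} adapt arguments of \cite{Gou,GL}, and the uniqueness argument in Lemma \ref{lem:martin} goes back to Ancona (\cite{Anc}). These lemmas overlap with \cite{BS}. We prove them under our hypotheses, with the uniformity in $s$ that we need. The differential equation in Lemma \ref{lem:sqrt} is an idea of \cite{GL}. We evaluate its constant with a conformal measure and the Na\"\i m kernel, in the spirit of \cite{LL}. The proof of Proposition \ref{prop:res} resembles Kato's criterion for holomorphic semigroups (\cite{Kato}). The passage to closed orbits follows \cite{La1}, and the last step of the proof of Theorem \ref{thm:geo} reverses an argument of \cite{Ro1}.
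\end{rem}

\section{Preliminaries}

All words are admissible, and the empty word is allowed. Let $d_\theta(\omega,\omega'):=\theta^k$, where $k$ is the length of the longest common initial block of $\omega$ and $\omega'$. We fix $\theta\in(0,1)$ such that $\varphi$ and $\tau$ are Lipschitz for $d_\theta$. The identity of $G$ is $e$. The \emph{fibre} over $x\in G$ is $X_x:=\Sigma\times\{x\}$, and $\1_x$ is its indicator function. We fix $\omega^0\in\Sigma$. For a function $f$ and a measure $m$ on $X$, we abbreviate
\[
f(x):=f(\omega^0,x),\qquad m(x):=m(X_x).
\]
Let $\|f\|_x$ be the sum of $\sup_{X_x}|f|$ and the largest Lipschitz constant of $f$ on the sets $[i]\times\{x\}$, $i\in I$. The norms of our two spaces are given by
\[
\|f\|_\HH^2:=\sum_{x\in G}\sup_{X_x}|f|^2,\qquad \|f\|_\BB^2:=\sum_{x\in G}\|f\|_x^2 .
\]
The map $s\mapsto\LL_s$ is entire on both spaces. For real $s$, the spectral radius on $\HH$ is positive, because $T$ has periodic points. Increasing $s$ by $r$ multiplies it by a factor between $\e^{-r\max\tau}$ and $\e^{-r\min\tau}$. So $\delta$ is well defined.

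From now on $(\varphi,\tau)$ is boundedly symmetric. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if also $B\lesssim A$. Real parameters $s$ lie in $[\delta,\delta+1]$, and implied constants never depend on $s$.

We give $G$ the word metric $d$ of the generating set $\Psi(I)^{\pm1}$, and write $|x|:=d(e,x)$. A word $w$ with $x\Psi(w)=y$ is called a \emph{path} from $x$ to $y$. It visits the points $x\Psi(w_1\dots w_j)$, and its \emph{weight} is $W_s(w):=\e^{\varphi(w)-s\tau(w)}$. Bounded distortion gives $W_s(ww')\asymp W_s(w)W_s(w')$. By irreducibility, for all $i,j\in I$ and $g\in G$ there is a word $w$ such that
\begin{equation}\label{eq:connect}
iwj\text{ is admissible},\qquad\Psi(w)=g,\qquad|w|\lesssim1+|g| .
\end{equation}
The \emph{Green operator} and the \emph{Green function} are
\[
R_s:=\sum_{n\ge0}\LL_s^n,\qquad\GG_s(x,y):=\sum_{w:\ x\Psi(w)=y}W_s(w).
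\]
Bounded symmetry and \eqref{eq:connect} show, respectively, that
\begin{equation}\label{eq:green}
\GG_s(x,y)\asymp\GG_s(y,x),\qquad\GG_s(x,y)\asymp\GG_s(x',y')\quad\text{if }d(x,x'),\,d(y,y')\le1 .
\end{equation}

A function $f\ge0$ on $X$ is \emph{$B$-regular} if $f(\omega,x)\le\e^{Bd_\theta(\omega,\omega')}f(\omega',x)$ whenever $\omega_1=\omega_1'$. There is $B_0$ such that $\LL_s^n$ maps $B$-regular functions to $(B_0+\theta^n(B-B_0))$-regular functions. A \emph{source at $x$} is a non-zero function supported on $X_x$ which is $(B_0+\operatorname{Lip}\log\tau)$-regular. Examples are $\1_x$ and $\1_x\tau R_s\1_y$. A source is comparable to its maximum on some set $[i]\times\{x\}$. Hence \eqref{eq:connect} gives
\begin{equation}\label{eq:source}
R_sf(p)\asymp\GG_s(x,y)\max f\qquad\text{for each source $f$ at $x$ and each }p\in X_y .
\end{equation}

A \emph{harmonic function} is a function $h$ with $\LL_\delta h=h$ which is $B$-regular for some $B$. It is then $B_0$-regular. A \emph{harmonic measure} is a Radon measure $m$ on $X$ with $\LL_\delta^*m=m$. By \eqref{eq:connect} and bounded distortion, for $d(x,y)\le1$, $p\in X_y$ and every word $w$,
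\begin{equation}\label{eq:harm}
h(p)\asymp h(x),\qquad m(y)\asymp m(x),\qquad m([w]\times\{x\})\asymp W_\delta(w)\,m(x\Psi(w)).
\end{equation}
The constants do not depend on $h$ or $m$.

Suppose that $s_n>\delta$, $s_n\to\delta$ and $|x_n|\to\infty$. Let $f_n$ be a source at $x_n$, and let $p_n\in X_{x_n}$. Define functions $h_n$ and measures $m_n$ by
\begin{equation}\label{eq:kernels}
h_n:=\frac{R_{s_n}f_n}{R_{s_n}f_n(e)},\qquad\int f\,dm_n:=\frac{R_{s_n}f(p_n)}{R_{s_n}\1_e(p_n)} .
\end{equation}
Both sequences are locally bounded by \eqref{eq:green} and \eqref{eq:source}, and the $h_n$ are uniformly regular. So they are relatively compact for locally uniform and vague convergence, respectively. All limit points are harmonic and satisfy $h(e)=m(e)=1$.

Now let $G$ be non-elementary hyperbolic, with compactification $\overline G=G\cup\partial G$. We write $(x|y)_z$ for the Gromov product, and omit $z$ when $z=e$. Besides thin triangles, we use the following standard facts (see \cite{GH,Gou}, and \cite{dlH} for the last one).
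\begin{itemize}
\item[(H1)] There is $C$ such that, for all $x,y\in G$, some $g$ with $|g|\le C$ satisfies $|xgy|\ge|x|+|y|-C$.
\item[(H2)] There are $\alpha>0$ and a compatible metric $\varrho$ on $\overline G$ with $\varrho(x,y)\asymp\e^{-\alpha(x|y)}$ for $x\ne y$. In particular, there is $C_1$ such that $\varrho(z,z')\le C_1\e^{-\alpha|z|}$ if $d(z,z')\le1$.
\item[(H3)] If $u$ is supported in the ball $B(e,n)$, then convolution by $u$ has norm at most $P(n)\|u\|_{\ell^2}$ on $\ell^2(G)$, where $P$ is a fixed polynomial.
\end{itemize}

We also use three published theorems.

\begin{thm}[\cite{J2}]\label{thm:rec}
Let $\psi$ be H\"older continuous on $\Sigma$, and let $P$ be its Gurevi\v c pressure with respect to $T$. If $\psi$ is recurrent for $T$, that is, if $\sum_{\Psi(w)=e}\e^{\psi(w)-|w|P}=\infty$, then $G$ is amenable.
\end{thm}

\begin{thm}[\cite{Ro2,MYJ}]\label{thm:half}
If $\Gamma$ is non-elementary and convex cocompact, and $N$ is an infinite normal subgroup, then $\delta_N>\delta_\Gamma/2$.
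\end{thm}

\begin{thm}[\cite{Bow,BR}]\label{thm:bowen}
Let $\Gamma$ be non-elementary and let $\Omega$ be the non-wandering set of the geodesic flow of $M$. Then $\Omega$ has Markov sections consisting of arbitrarily small rectangles, with arbitrarily small return times, and with the following properties. The associated two-sided Markov shift is topologically mixing and the return time is H\"older continuous. The coding map $\Pi$ from the suspension flow onto $\Omega$ is a continuous, bounded-to-one semiconjugacy. There is a closed set $Z\subset\Omega$ such that the orbits meeting $Z$ form a meagre set, $\Pi$ is injective over all other orbits, and each closed orbit meeting $Z$ lies in $Z$.
\end{thm}

\section{Proofs}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Take $f_n=\1_{x_n}$ in \eqref{eq:kernels} and pass to a subsequence. By \eqref{eq:green} and \eqref{eq:source}, we obtain harmonic $h$ and $m$ with $h(x)\asymp m(x)$. The measure $\mu:=hm$ is $T$-invariant, and \eqref{eq:harm} gives
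\begin{equation}\label{eq:gibbs}
\mu([w]\times\{x\})\asymp h(x)\,W_\delta(w)\,h(x\Psi(w)).
\end{equation}
In particular $\mu(x)\asymp h(x)^2$, and $\mu([w]\times\{x\})/\mu(x)$ is bounded below in terms of $|w|$. Let $|f|_2$ be the norm of $L^2(\mu)$, and put
\[
P_zf:=h^{-1}\LL_{\delta+z}(hf),\qquad|f|_\infty^2:=\sum_x\mu(x)\sup_{X_x}|f|^2,\qquad|f|_\theta^2:=\sum_x\mu(x)\|f\|_x^2 .
\]
Since $|f|_\theta\asymp\|hf\|_\BB$, we may work with $P_z$ and $|\cdot|_\theta$. We restrict $z$ to a bounded subset of $\{\Re z\ge0\}$. The operator $P_0$ is the adjoint of the isometry $f\mapsto f\circ T$ of $L^2(\mu)$. So $P_z=P_0\e^{-z\tau}$ is a contraction of $L^2(\mu)$.

We first compare $f$ with functions that are constant on fibres. Let $\hat f$ have the value $\sup_{X_x}|f|+\theta^n\|f\|_x$ on $X_x$. The usual distortion estimate gives
\[
\|P_z^nf\|_x\lesssim\e^{-n\Re z\min\tau}\sup_{X_x}P_0^n\hat f .
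\]
The function $P_0^n\hat f$ is $2B_0$-regular, so $|P_0^n\hat f|_\infty\lesssim|P_0^n\hat f|_2\le|\hat f|_2$. Therefore
\begin{equation}\label{eq:LY}
|P_z^nf|_\theta\lesssim\e^{-n\Re z\min\tau}\big(|f|_\infty+\theta^n|f|_\theta\big).
\end{equation}
This proves invertibility for $\Re z>0$. Averaging over cylinders of length $k$ gives $|f|_\infty\le\theta^k|f|_\theta+C_k|f|_2$. Hence $|P_z^nf|_\theta\le\frac12|f|_\theta+C|f|_2$ for some fixed $n$, and so
\begin{equation}\label{eq:apriori}
|f|_\theta\lesssim|f|_2+|(1-P_z)f|_\theta .
\end{equation}

Next put $\bar f(\omega,x):=f(x)$ and fix $k$. For each word $w$ of length $k$, irreducibility provides a cylinder $Y\subset[w]$ and an integer $n$ such that $T^n$ maps $Y\times\{x\}$ into $[\omega^0_1\dots\omega^0_k]\times\{x\}$ for every $x$. On $[w]\times\{x\}$ we then have
\[
|f-\bar f|\le2\theta^k\|f\|_x+\inf_{Y\times\{x\}}|f\circ T^n-f| .
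\]
Summing the squares with weights $\mu(x)$, we obtain
\begin{equation}\label{eq:flat}
|f-\bar f|_\infty\le2\theta^k|f|_\theta+C_k|f\circ T-f|_2 .
\end{equation}

Suppose that one of the two remaining assertions fails. Then there are $z_j\to i\beta$ with $\Re z_j>0$, where $\beta=0$ or $\beta\Lambda\not\subset2\pi\Z$, and there are functions $f_j$ with
\[
|f_j|_\theta=1,\qquad|(1-P_{z_j})f_j|_\theta=\epsilon_j|z_j|,\qquad\epsilon_j\to0 .
\]
We drop the index $j$. By \eqref{eq:apriori}, $|f|_2$ stays bounded away from zero. Since $|f-P_z^nf|_2\le n\epsilon|z|$, we have
\begin{equation}\label{eq:phase}
|f\circ T^n-\e^{-zS_n\tau}f|_2^2\le2|f|_2^2-2\Re\langle P_z^nf,f\rangle\le2n\epsilon|z| .
\end{equation}

\emph{The case $\beta=0$.} By \eqref{eq:phase} with $n=1$ and \eqref{eq:flat}, we have $|f-\bar f|_\infty\to0$. Put $t:=1/(2|z|)$, which tends to infinity. Then \eqref{eq:phase} shows that $|\bar f\circ T^n-\e^{-zS_n\tau}\bar f|_2\to0$, uniformly for $n\le4t/\min\tau$. For integers $k$, define
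\[
E_k(x,y):=h(x)h(y)\sum_{w:\ x\Psi(w)=y,\ k\le\tau(w)<k+1}W_\delta(w).
\]
Each $\omega\in\Sigma$ has boundedly many initial blocks $w$ with $k\le\tau(w)<k+1$. The number of such blocks with $t\le k\le2t$ is at least a constant times $t$. So \eqref{eq:gibbs} gives
\begin{equation}\label{eq:marg}
\sum_yE_k(x,y)\lesssim\mu(x),\qquad\sum_{t\le k\le2t}\sum_yE_k(x,y)\gtrsim t\mu(x).
\end{equation}
We sum $|\bar f\circ T^n-\e^{-zS_n\tau}\bar f|_2^2$ over $n$ and use \eqref{eq:gibbs}. A bounded change of $S_n\tau$ changes $\e^{-zS_n\tau}$ by $O(|z|)$, so
\begin{equation}\label{eq:forward}
\sum_{k\le3t}\sum_{x,y}E_k(x,y)\,|f(y)-\e^{-zk}f(x)|^2=o(t).
\end{equation}
By bounded symmetry, $E_k(x,y)\lesssim\sum_{|l-k|\le C+1}E_l(y,x)$. With \eqref{eq:forward} and the first bound in \eqref{eq:marg}, this gives
\begin{equation}\label{eq:backward}
\sum_{t\le k\le2t}\sum_{x,y}E_k(x,y)\,|f(x)-\e^{-zk}f(y)|^2=o(t).
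\end{equation}
Now write
\[
(1-\e^{-2zk})f(x)=\big(f(x)-\e^{-zk}f(y)\big)+\e^{-zk}\big(f(y)-\e^{-zk}f(x)\big).
\]
For $t\le k\le2t$ we have $1\le|2zk|\le2$, so $|1-\e^{-2zk}|\gtrsim1$. Hence \eqref{eq:marg}--\eqref{eq:backward} yield $t|\bar f|_2^2=o(t)$. This contradicts the lower bound on $|f|_2$.

\emph{The case $\beta\Lambda\not\subset2\pi\Z$.} Choose $\omega$ and $n$ with $T^n(\omega,e)=(\omega,e)$ and $\zeta:=\e^{-i\beta S_n\tau(\omega)}\ne1$. By \eqref{eq:phase}, the function $|f|\circ T-|f|$ tends to zero in $L^2(\mu)$. Applying \eqref{eq:flat} to $|f|$, we see that $\sum_x\mu(x)|f(\omega,x)|^2$ stays bounded away from zero. On the other hand, if $Y$ is the cylinder of length $n+k$ containing $\omega$, then
\[
|1-\zeta|\,|f(\omega,x)|\le C\theta^k\|f\|_x+\inf_{Y\times\{x\}}|f\circ T^n-\e^{-i\beta S_n\tau}f| ,
\]
with $C$ independent of $k$. We sum the squares with weights $\mu(x)$ and use \eqref{eq:phase}. Letting first $j$ and then $k$ tend to infinity gives a contradiction.
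\end{proof}

For the rest of the paper, $G$ is non-elementary hyperbolic. We put
\[
a_n(s):=\sum_{|x|=n}\GG_s(e,x)^2 .
\]

\begin{lem}\label{lem:sphere}
The function $\GG_\delta$ is finite. Moreover, $\GG_s(x,y)\GG_s(y,z)\lesssim\GG_s(x,z)$ and $a_n(s)\lesssim1$.
\end{lem}

\begin{proof}
For $s>\delta$ we have $R_s\1_e\in\HH$, so $\sum_na_n(s)<\infty$ by \eqref{eq:source}. In particular, the Gurevi\v c pressure of $\varphi-\delta\tau$ is at most zero. Since $G$ is not amenable, Theorem \ref{thm:rec} and \eqref{eq:green} show that $\GG_\delta$ is finite.

Let $F_s(x,y)$ be the total weight of the paths from $x$ to $y$ which visit $y$ only at their end. Then $\GG_s(x,y)\lesssim F_s(x,y)\GG_\delta(e,e)$. Joining such a path to a path from $y$ to $z$ by a word from \eqref{eq:connect} with $g=e$ is a bounded-to-one operation. This proves the first inequality.

For $|x|=k$ and $|y|=n$, choose $g$ as in (H1). The map $(x,y)\mapsto xgy$ is bounded-to-one, because $x$ is close to the point at distance $k$ from $e$ on a geodesic to $xgy$. Hence $a_k(s)a_n(s)\lesssim\sum_{|j|\le C}a_{k+n+j}(s)$. For $s>\delta$, the finite number $a:=\max_na_n(s)$ therefore satisfies $a^2\lesssim a$. The case $s=\delta$ follows by monotone convergence.
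\end{proof}

\begin{lem}\label{lem:avoid}
For all $D,L>0$ there is $n_0$ with the following property. If $n\ge n_0$ and $(x|y)_z\le D$, then the paths from $x$ to $y$ which avoid $B(z,n)$ have total weight at most $\e^{-Ln}$.
\end{lem}

\begin{proof}
We may assume that $s=\delta$, $z=e$ and $|x|,|y|>n>D$. Then $\varrho(x,y)\ge c$ for some $c=c(D)>0$. Fix an integer $k>2L/\alpha$. In this proof, constants may depend on $D$ and $k$.

Divide $[0,c]$ into $2k+3$ equal intervals. Choose $r_0<\dots<r_k$ independently and uniformly in the intervals in even position, and put
\[
A_i:=\{u\in G:|u|>n,\ |\varrho(x,u)-r_i|\le C_1\e^{-\alpha|u|}\}.
\]
By (H2), a path from $x$ to $y$ avoiding $B(e,n)$ visits $A_0,\dots,A_k$ in this order. A point $u$ belongs to $A_i$ with probability $O(\e^{-\alpha|u|})$. For large $n$, the sets $\{x\},A_0,\dots,A_k,\{y\}$ are uniformly separated for $\varrho$. So points of different sets have Gromov product at most some $D'=D'(D,k)$.

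Given $g\in G$, there are $O(1+|g|)$ pairs $(u,v)$ with $u^{-1}v=g$ and $(u|v)\le D'$, because $u^{-1}$ lies near a geodesic from $e$ to $g$. If $|u|,|v|>n$, then $|u|+|v|\ge n+|g|/2$. So Lemma \ref{lem:sphere} gives
\[
\mathbb E\sum_{u\in A_i,\,v\in A_{i+1}}\GG_\delta(u,v)^2\lesssim\e^{-\alpha n}\sum_{j\ge0}(1+j)\e^{-\alpha j/2}a_j(\delta)\lesssim\e^{-\alpha n}.
\]
The points $u$ with $|u|=j$ and $(x|u)\le D'$ lie in boundedly many spheres about $x$. Hence $\mathbb E\sum_{u\in A_0}\GG_\delta(x,u)^2\lesssim\sum_j\e^{-\alpha j}\lesssim1$, and likewise $\mathbb E\sum_{u\in A_k}\GG_\delta(u,y)^2\lesssim1$.

Fix $r_0,\dots,r_k$ such that each of these $k+2$ sums is at most $k+3$ times its expectation. By the Cauchy-Schwarz inequality, the weight in question is at most a constant times
\[
\sum_{u_0\in A_0,\dots,u_k\in A_k}\GG_\delta(x,u_0)\GG_\delta(u_0,u_1)\cdots\GG_\delta(u_k,y)\lesssim\e^{-k\alpha n/2}.\qedhere
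\]
\end{proof}

\begin{lem}\label{lem:ancona}
If $(x|y)_z\le D$, then, with constants depending on $D$,
\begin{equation}\label{eq:ancona}
\GG_s(x,y)\asymp\GG_s(x,z)\,\GG_s(z,y).
\end{equation}
Moreover, $\sum_na_n(\delta)=\infty$.
\end{lem}

\begin{proof}
The lower bound is in Lemma \ref{lem:sphere}. For the upper bound, \eqref{eq:green} allows us to assume that $z=c(0)$ for a geodesic $c$ from $x$ to $y$. Choose a path from $x$ to $y$ at random, with probability proportional to its weight.

We shorten this path in steps. At each step we have integers $k,l\ge0$ and a subpath from a point $u\in B(c(-k),k/10)$ to a point $v\in B(c(l),l/10)$. We start with the whole path, $k=d(x,z)$ and $l=d(z,y)$. If $k\ge l$, we replace $k$ by $k':=\lfloor k/2\rfloor$ and delete the part of the subpath before its first visit to $B(c(-k'),k'/10)$. If $l>k$, we halve $l$ in the same way and delete the part after the last visit to the corresponding ball. A step \emph{fails} if the subpath misses the ball. We stop when $\max\{k,l\}\le k_0$, where $k_0$ is a large constant.

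Consider a step with $k\ge l$, the other case being symmetric. Condition on the parts deleted so far. The remaining subpath can be any path from $u$ to $v$ that is compatible with the two adjacent letters. Its conditional probability is proportional to its weight, up to a bounded factor. Since $d(u,v)\le3k$, these paths have total weight at least $\e^{-Ck}$ by \eqref{eq:connect}. For large $k$, hyperbolicity bounds $(u|v)_{c(-k')}$ by a constant depending only on $G$. So Lemma \ref{lem:avoid}, with $L$ large, shows that the step fails with conditional probability at most $\e^{-k}$, provided that $k_0$ is large.

The probability that some step fails is thus at most $2\sum_{k>k_0}\e^{-k}<1/2$. If no step fails, then the path meets $B(z,2k_0)$. Hence
\[
\GG_s(x,y)\lesssim\sum_{u\in B(z,2k_0)}\GG_s(x,u)\GG_s(u,y)\lesssim\GG_s(x,z)\GG_s(z,y).
\]

It follows that $a_{k+n}(\delta)\lesssim a_k(\delta)a_n(\delta)$. If $\sum_na_n(\delta)$ were finite, then $a_n(\delta)$ would decay exponentially. By (H3), the kernel $\GG_\delta$ would then be bounded on $\ell^2(G)$. So the operators $\sum_{j\le n}\LL_\delta^j$ would be uniformly bounded on $\HH$. Since $(n+1)\LL_\delta^n\le(\sum_{j\le n}\LL_\delta^j)^2$ on non-negative functions, we would get $\|\LL_\delta^n\|_\HH\to0$. This contradicts the definition of $\delta$.
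\end{proof}

\begin{lem}\label{lem:martin}
\begin{enumerate}
\item For each $\xi\in\partial G$ there are a harmonic function $h_\xi$ and a harmonic measure $m_\xi$ such that the sequences in \eqref{eq:kernels} converge to $h_\xi$ and $m_\xi$ whenever $x_n\to\xi$.
\item For distinct $\xi,\zeta\in\partial G$ there is $\Theta(\xi,\zeta)\in(0,\infty)$ with the following property. Let $s_n>\delta$ tend to $\delta$, let $f_n$ be a source at $x_n\to\xi$, and let $p_n\in X_{y_n}$ with $y_n\to\zeta$. Then
\[
R_{s_n}f_n(p_n)\sim\Theta(\xi,\zeta)\,R_{s_n}f_n(e)\,R_{s_n}\1_e(p_n).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $K(y):=\liminf_{x\to\xi}\GG_\delta(x,y)/\GG_\delta(x,e)$. Given $y$, take a point $c$ far out on a ray from $e$ to $\xi$. For all $x$ in some neighbourhood $U$ of $\xi$, the products $(x|y)_c$ and $(x|e)_c$ are bounded by a constant depending only on $G$. So $\GG_s(x,y)/\GG_s(x,e)\asymp\GG_s(c,y)/\GG_s(c,e)$ by \eqref{eq:ancona}. The right side is continuous in $s$. Hence, with constants independent of $y$ and $\xi$,
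\begin{equation}\label{eq:K}
\GG_s(x,y)\asymp K(y)\,\GG_s(x,e)\qquad\text{for $x\in U$ and $s$ close enough to $\delta$.}
\end{equation}
Thus all limit points of \eqref{eq:kernels} satisfy $h(y)\asymp K(y)\asymp m(y)$.

We claim that every harmonic function $h$ with $\sup_yh(y)/K(y)<\infty$ satisfies $h(y)\asymp h(e)K(y)$. For $s>\delta$ we have $\LL_s^nh\to0$ pointwise, so $h=R_s(h-\LL_sh)$. Since $h-\LL_sh\asymp(s-\delta)h$, we obtain
\begin{equation}\label{eq:riesz}
h(y)\asymp(s-\delta)\sum_{x\in G}h(x)\,\GG_s(x,y).
\end{equation}
For $x\notin U$, \eqref{eq:ancona} gives $h(x)\le C\GG_\delta(e,x)$, with $C$ depending on $h$ and $U$. The identity $R_\delta-R_s=R_s(\LL_\delta-\LL_s)R_\delta$ shows that
\[
(s-\delta)\sum_x\GG_\delta(e,x)\GG_s(x,y)\lesssim(R_\delta-R_s)\1_e(y)\longrightarrow0\qquad\text{as }s\downarrow\delta .
\]
So the terms with $x\notin U$ contribute $o(1)$ to \eqref{eq:riesz}, both at $y$ and at $e$. The claim now follows from \eqref{eq:K}.

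Let $h,h'$ be two limit points and put $c_0:=\inf_Xh/h'$. For $0<c<c_0$, we have $h-ch'\ge(1-c/c_0)h$. So $h-ch'$ is $B$-regular for some $B$, and hence $B_0$-regular. Letting $c\uparrow c_0$, we see that $h-c_0h'$ is harmonic. If it were non-zero, then the claim and \eqref{eq:harm} would bound it below by a positive multiple of $h'$, contrary to the choice of $c_0$. So $h=c_0h'$, and the normalisation gives $h=h'$.

A harmonic measure satisfies $m=R_s^*\big((1-\e^{-(s-\delta)\tau})m\big)$. By \eqref{eq:green}, it therefore satisfies \eqref{eq:riesz}, and the claim holds for harmonic measures too. By \eqref{eq:harm}, harmonic measures with comparable masses on all fibres are comparable as measures. The same subtraction argument then shows that there is only one limit measure.

(2) Let $\chi$ be a $\varrho$-Lipschitz function on $\overline G$ which equals $0$ near $\xi$ and $1$ near $\zeta$. We regard $\chi$ as a function on $X$ and put $[\chi,\LL_s]u:=\chi\LL_su-\LL_s(\chi u)$. For $s>\delta$ we have $\chi R_s-R_s\chi=R_s[\chi,\LL_s]R_s$ on $\HH$. Form $h_n$ from $f_n$ and $m_n$ from $p_n$, as in \eqref{eq:kernels}. For large $n$, the identity gives
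\[
\frac{R_{s_n}f_n(p_n)}{R_{s_n}f_n(e)\,R_{s_n}\1_e(p_n)}=\sum_{z\in G}\int_{X_z}[\chi,\LL_{s_n}]h_n\,dm_n .
\]
The terms vanish for $z$ in fixed neighbourhoods of $\xi$ and $\zeta$. By (H2) and \eqref{eq:ancona}, the other terms are $O(\e^{-\alpha|z|}\GG_\delta(e,z)^2)$, uniformly for large $n$. This bound is summable by Lemma \ref{lem:sphere}. By (1) and dominated convergence, the sum tends to $\Theta(\xi,\zeta):=\int[\chi,\LL_\delta]h_\xi\,dm_\zeta$. The left side is bounded below by \eqref{eq:source} and Lemma \ref{lem:sphere}, so the limit is positive.
\end{proof}

These limits exist along all sequences, so they depend continuously on $\xi$ and $\zeta$, and the convergence is uniform in the position of $p_n$ in its fibre.

\begin{lem}\label{lem:sqrt}
We have $\sum_na_n(s)\asymp(s-\delta)^{-1/2}$ for $s>\delta$. There are $c>0$ and a probability measure $\nu$ on $\partial G$ such that, for $f$ and $p$ as in Theorem \ref{thm:llt},
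\[
\lim_{s\downarrow\delta}\ -\sqrt{s-\delta}\ \partial_sR_sf(p)=\sqrt\pi\,Q(f,p),\quad\text{where }Q(f,p):=c\int_{\partial G}h_\xi(p)\Big(\int f\,dm_\xi\Big)d\nu(\xi).
\]
\end{lem}

\begin{proof}
Let $s>\delta$, and write $R:=R_s$ and $u^x:=R\1_x$. Define the $G$-invariant functions
\begin{gather*}
H(x,z):=R(\1_z\tau u^x)(x),\qquad\widetilde H(x,z):=u^x(z)\,u^z(x),\\
J(x,y,z):=R\big(\1_z\tau R(\1_y\tau u^x)\big)(x).
\end{gather*}
By \eqref{eq:source}, $H(x,z)\asymp\widetilde H(x,z)\asymp\GG_s(x,z)^2$ and $J(x,y,z)\asymp\GG_s(x,y)\GG_s(y,z)\GG_s(z,x)$. Put\[
\eta(s):=\sum_zH(e,z)=R\tau R\1_e(e),\qquad\tilde\eta(s):=\sum_z\widetilde H(e,z).
\]
Both are comparable to $\sum_na_n(s)$, so both tend to infinity as $s\downarrow\delta$ by Lemma \ref{lem:ancona}. Let $\nu_s$ and $\tilde\nu_s$ be the probability measures on $G$ proportional to $H(e,\cdot)$ and $\widetilde H(e,\cdot)$.

\emph{Step 1: the measures $\nu_s$ and $\tilde\nu_s$ have a common weak limit $\nu$.} Every limit point on $\overline G$ is carried by $\partial G$. For fixed $g$, the ratios $H(g,z)/H(e,z)$ and $\widetilde H(g,z)/\widetilde H(e,z)$ are bounded. By Lemma \ref{lem:martin} (1), both tend to $k(g,\xi):=m_\xi(g)h_\xi(g)$ as $z\to\xi$ and $s\downarrow\delta$. Bounded functions that converge in this joint sense can be integrated against weakly convergent measures. So each limit point $\nu$ satisfies
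\begin{equation}\label{eq:conf}
g_*\nu=k(g,\cdot)\,\nu\qquad\text{for all }g\in G .
\end{equation}

Let $\nu$ be any probability measure on $\partial G$ with \eqref{eq:conf}. There are a finite set $F\subset G$ and $\epsilon>0$ such that each $Y\subset\partial G$ of diameter less than $\epsilon$ is disjoint from $gY$ for some $g\in F$. This holds by compactness, since $G$ fixes no boundary point. By \eqref{eq:conf}, such Borel sets satisfy $\nu(\partial G\setminus Y)\gtrsim1$.

For a large fixed $D$, consider the shadows $O(g):=\{\xi:(e|\xi)_g\le D\}$. The complement of $g^{-1}O(g)$ has diameter less than $\epsilon$. On $O(g)$ we have $k(g,\cdot)\asymp\GG_\delta(e,g)^{-2}$ by \eqref{eq:ancona}. Hence $\nu(O(g))\asymp\GG_\delta(e,g)^2$. The shadows with $|g|=n$ cover $\partial G$ with bounded multiplicity, and their diameters tend to zero. It follows that any two probability measures $\nu,\nu'$ with \eqref{eq:conf} are comparable. If $c_0$ is maximal with $\nu\ge c_0\nu'$, then $\nu-c_0\nu'$ satisfies \eqref{eq:conf} and is not comparable to $\nu'$. So it vanishes, and $\nu=\nu'$.

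This proves Step 1. The measure $\nu$ has full support by \eqref{eq:conf} and the minimality of the action on $\partial G$. We also note that $\eta=\sum_xH(x,e)$, and that $H(x,e)/\widetilde H(e,x)\to\int_{X_e}\tau h_\xi\,dm_\xi$ as $x\to\xi$ and $s\downarrow\delta$. Hence $\eta/\tilde\eta$ has a positive limit.

\emph{Step 2: the ratio $-\eta'/\eta^3$ has a positive limit.} We have
\begin{equation}\label{eq:derivative}
\partial_sR=-R\LL_s\tau R=-(R-1)\tau R ,
\end{equation}
and therefore $-\eta'=2\sum_{y,z}J(e,y,z)+O(\eta)$.

Choose $D_1$ large, and then $D_2$ large compared with $D_1$. Let $\kappa_0:\overline G^3\to[0,1]$ be continuous, equal to one if all three pairwise Gromov products are at most $D_1$, and equal to zero if one of them is at least $D_2$. Every triple in $G$ has an approximate centre, which is unique up to bounded distance. So $\sum_g\kappa_0(gx,gy,gz)\ge1$ on $G^3$. Where $\kappa_0\ne0$, only the $g$ in a fixed finite set $F'$ contribute to this sum. Hence
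\[
\kappa:=\kappa_0\Big/\max\Big\{1,\sum_{g\in F'}\kappa_0\circ g\Big\}
\]
is continuous on $\overline G^3$ and satisfies $\sum_g\kappa\circ g=1$ on $G^3$. By the invariance of $J$,
\begin{equation}\label{eq:triple}
\frac1{\tilde\eta\eta^2}\sum_{y,z}J(e,y,z)=\iiint\frac{\kappa(x,y,z)\,J(x,y,z)}{\widetilde H(e,x)H(e,y)H(e,z)}\,d\tilde\nu_s(x)\,d\nu_s(y)\,d\nu_s(z).
\end{equation}
The integrand is uniformly bounded by \eqref{eq:ancona}. It vanishes near every triple of boundary points with two equal entries.

Let $s\downarrow\delta$, and let $(x,y,z)$ tend to a triple $(\xi_1,\xi_2,\xi_3)$ of distinct boundary points. Lemma \ref{lem:martin} (2) gives
\begin{align*}
u^x&\sim\Theta(\xi_1,\xi_2)\,u^x(e)\,u^e&&\text{uniformly on }X_y,\\
R(\1_y\tau u^e)&\sim\Theta(\xi_2,\xi_3)\,H(e,y)\,u^e&&\text{uniformly on }X_z,\\
R(\1_z\tau u^e)(x)&\sim\Theta(\xi_3,\xi_1)\,H(e,z)\,u^e(x).
\end{align*}
Since $R$ is positive, we may substitute these relations into $J$ one after another. So the integrand tends to
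\[
\kappa(\xi_1,\xi_2,\xi_3)\,\Theta(\xi_1,\xi_2)\,\Theta(\xi_2,\xi_3)\,\Theta(\xi_3,\xi_1).
\]
By Step 1, \eqref{eq:triple} converges to the integral of this function against $\nu^{\otimes3}$. The integral is positive, because $\nu$ has full support. This proves Step 2.

\emph{Step 3: conclusion.} As $s\downarrow\delta$, the function $\eta^{-2}$ tends to zero and its derivative has a positive limit. So $\eta(s)\sim c\sqrt\pi\,(s-\delta)^{-1/2}$ for some $c>0$. By \eqref{eq:derivative},
\[
-\partial_sRf(p)=\sum_zR(\1_z\tau Rf)(p)+O(1).
\]
The ratio of the $z$-th term to $H(e,z)$ is bounded. By Lemma \ref{lem:martin} (1), it tends to $h_\xi(p)\int f\,dm_\xi$ as $z\to\xi$ and $s\downarrow\delta$. Step 1 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:llt}]
Take $Q$ from Lemma \ref{lem:sqrt}. It is positive by \eqref{eq:harm}. By approximation from above and below, we may assume that $f$ is locally constant. Constants may now depend on $f$ and $p$. Put $\Phi(z):=-\partial_sR_sf(p)|_{s=\delta+z}$ and $Q:=Q(f,p)$.

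By Proposition \ref{prop:res} and the Neumann series, $R_{\delta+z}=(1-\LL_{\delta+z})^{-1}$ extends holomorphically, as an operator on $\BB$, to a sector
\[
S:=\{z:0<|z|<\epsilon,\ \Re z>-\epsilon|z|\},
\]
and there it has norm $O(1/|z|)$. For $z\in S$ put $s:=\delta+|z|$ and $\Delta:=\LL_{\delta+z}-\LL_s$. Then $\|\Delta\|_\BB\lesssim|z|$, and
\begin{equation}\label{eq:resid}
R_{\delta+z}=(1+R_{\delta+z}\Delta)R_s=R_s(1+\Delta R_{\delta+z}),
\end{equation}
where the operators in parentheses are uniformly bounded.

The function $f$ is a difference of two compactly supported regular functions. So \eqref{eq:source} and Lemma \ref{lem:sqrt} give $\|R_sf\|_\BB^2\lesssim\sum_na_n(s)\lesssim|z|^{-1/2}$. By \eqref{eq:green} and the Cauchy-Schwarz inequality, the functional $u\mapsto R_su(p)$ on $\BB$ also has norm $O(|z|^{-1/4})$. By \eqref{eq:resid}, both bounds hold with $R_{\delta+z}$ in place of $R_s$. Now \eqref{eq:derivative} yields
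\[
|\Phi(z)|\lesssim|z|^{-1/2}\qquad\text{for }z\in S .
\]
Cauchy's estimate gives $|\Phi'(i\beta)|\lesssim|\beta|^{-3/2}$ for small real $\beta\ne0$. By Lemma \ref{lem:sqrt} and Vitali's theorem,
\begin{equation}\label{eq:vitali}
t^{-1/2}\Phi(z/t)\longrightarrow\sqrt\pi\,Q\,z^{-1/2}\qquad\text{as }t\to\infty,\text{ for }\Re z\ge0,\ z\ne0 .
\end{equation}

Suppose that $\Lambda=\R$. By Proposition \ref{prop:res}, $\Phi$ is holomorphic at $i\beta$ for every real $\beta\ne0$. For $\Re z>0$ we have $\Phi(z)=\int\e^{-zr}dV(r)$. Here $V$ is the positive measure which, for each pair $(n,q)$ with $T^nq=p$, puts mass $r\e^{-\delta r}\e^{S_n\varphi(q)}f(q)$ at $r=S_n\tau(q)$. Put
\[
\psi_0(r):=\Big(\frac{\sin r}{r}\Big)^4+\Big(\frac{\sin\pi r}{r}\Big)^4>0,\qquad\psi(r):=\e^{i\lambda r}\psi_0(r),
\]
where $\lambda$ is real. The Fourier transform $\hat\psi$ is $C^1$ and has compact support. We apply Fourier inversion to $\e^{-\epsilon r}dV(r)$ and let $\epsilon\downarrow0$, using monotone convergence for $\lambda=0$ and then dominated convergence. This gives
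\[
\sqrt t\int\psi(t-r)\,dV(r)=\frac1{2\pi}\int_\R\e^{iy}\,\hat\psi(y/t)\,t^{-1/2}\Phi(iy/t)\,dy .
\]
The factor multiplying $\e^{iy}$ is $O(|y|^{-1/2})$ and has derivative $O(|y|^{-3/2})$, uniformly in $t$. By integration by parts, the range $|y|>Y$ contributes $O(Y^{-1/2})$. On $|y|\le Y$ we use \eqref{eq:vitali} and dominated convergence. Since $\frac1{2\pi}\int_\R\e^{iy}(iy)^{-1/2}dy=\pi^{-1/2}$, the right side tends to $Q\int\psi(r)\,dr$.

This holds for every $\lambda$. As in \cite[Chapter 10]{Bre}, L\'evy's continuity theorem now shows that the measures $\sqrt t\,V(t+\cdot)$ converge vaguely to $Q$ times Lebesgue measure. This is assertion (2).

Suppose that $\tau=1$ and $\Lambda=\Z$. Then $\Phi$ is holomorphic at $i\beta$ for $0<|\beta|\le\pi$, and
\[
n^{3/2}\e^{-\delta n}\LL_0^nf(p)=\frac1{2\pi}\int_{-\pi n}^{\pi n}\e^{iy}\,n^{-1/2}\Phi(iy/n)\,dy .
\]
The same estimates show that this tends to $Q$, which is assertion (1).
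\end{proof}

We turn to Theorem \ref{thm:geo} and put $G:=\Gamma/N$. Take a Markov section as in Theorem \ref{thm:bowen}, small compared with the injectivity radius. Fix a lift of each rectangle to the preimage $\widetilde\Omega\subset T^1\widetilde M$ of $\Omega$. Let $I$ be the set of allowed transitions between rectangles, and let $\Sigma$ be the resulting one-sided shift.

A transition $i$ leads from the chosen lift of one rectangle to the translate of the chosen lift of the next by an element $\gamma(i)\in\Gamma$. We extend $\gamma(\cdot)$ multiplicatively to words and put $\Psi(w):=\gamma(w)N$. The return time is cohomologous to a H\"older continuous function $\tau$ on $\Sigma$. We may take $\tau>0$, after replacing it by an ergodic average. Finally, put $\varphi:=0$.

\begin{lem}\label{lem:coding}
The map $w\mapsto\gamma(w)$ is bounded-to-one, and $d(o,\gamma(w)o)=\tau(w)+O(1)$. The extension $T$ is irreducible, the pair $(0,\tau)$ is boundedly symmetric, $\Lambda=\R$, and $\delta>\delta_\Gamma/2$.
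\end{lem}

\begin{proof}
A word $w$ codes a geodesic segment of length $\tau(w)+O(1)$ which starts near $o$ and ends near $\gamma(w)o$. This gives the distance estimate.

Consider the words with a given first letter, a given last letter and a given value of $\gamma(w)$. Extend them by a common past and by a common future which is not eventually periodic. We obtain distinct two-sided sequences. The corresponding geodesics of $\widetilde M$ cross the same lifted rectangles in the past and in the far future, so they coincide. A geodesic crosses a lifted rectangle boundedly often, and $\Pi$ is bounded-to-one. So there are boundedly many such words.

The groups $N$ and $\Gamma$ have the same limit set. Hence the geodesic flow on $N\backslash\widetilde\Omega$ has a residual set of points with dense forward orbit (\cite{Ebe}; compare \cite{DS}). Choose such an orbit whose projection misses $Z$. Its itinerary visits each lift to $N\backslash\widetilde\Omega$ of each rectangle infinitely often. So $T$ is irreducible.

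For each $\gamma\in\Gamma$, the points $o$ and $\gamma o$ lie within a uniformly bounded distance of a common geodesic in $\widetilde\Omega$. Coding the segment between them gives
\begin{equation}\label{eq:onto}
\gamma=a\,\gamma(w)\,b\qquad\text{for some word $w$ and some }a,b\in F,
\end{equation}
where $F\subset\Gamma$ is a fixed finite set.

Given a word $w$, write $\gamma(w)^{-1}=a\gamma(w')b$ in this way. Using \eqref{eq:connect}, extend $w'$ on the left and on the right by words of bounded length with $\Psi$-values $aN$ and $bN$. The resulting word $w^*$ satisfies $\Psi(w^*)=\Psi(w)^{-1}$ and $\tau(w^*)=\tau(w)+O(1)$. The map $w\mapsto w^*$ is bounded-to-one, because $w\mapsto\gamma(w)$ is. This proves bounded symmetry.

By \eqref{eq:onto}, the Poincar\'e series of $N$ at $s$ is $O(\GG_s(e,e))$. So $\delta\ge\delta_N>\delta_\Gamma/2$ by Theorem \ref{thm:half}.

Each closed geodesic has a periodic code which runs through it at most $k$ times, where $k$ bounds the multiplicity of $\Pi$. So $\Lambda$ contains $k!$ times each translation length of $N$. Hence $\Lambda=\R$.
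\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Put $E(t):=\e^{\delta t}(1+|t|)^{-3/2}$. Since $\delta>0$, we may sum Theorem \ref{thm:llt} (2) over unit intervals. This gives
\begin{equation}\label{eq:cumul}
\sum_{n\ge0}\ \sum_{T^nq=p,\ S_n\tau(q)\le t}f(q)\sim\delta^{-1}Q(f,p)\,E(t).
\end{equation}
For $\gamma\in\Gamma\setminus\{1\}$, let $A_\gamma$ be its oriented axis and $\ell(\gamma)$ its translation length. We use the standard bound $\#\{\gamma\in\Gamma:d(o,\gamma o)\le r\}\lesssim\e^{\delta_\Gamma r}$.

\emph{Step 1: periodic points.} Let $\lambda_t$ be the measure on $\Sigma$ which puts mass $1/E(t)$ at $\omega$ for each pair $(n,\omega)$ with $n\ge1$, $T^n(\omega,e)=(\omega,e)$ and $S_n\tau(\omega)\le t$. It is $\sigma$-invariant.

Let $w$ be a word of length $k$ and let $p\in[w]\times\{e\}$. For $n\ge k$, matching the first $n$ letters gives a bijection between the solutions in $[w]\times\{e\}$ of $T^nq=q$ and those of $T^nq=p$. This bijection changes $S_n\tau$ by $O(\theta^k)$. By \eqref{eq:cumul} and the regularity of $h_\xi$, every limit point of $\lambda_t([w])$ equals $\e^{O(\theta^k)}\lambda([w])$, where
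\[
\lambda:=\frac c\delta\int_{\partial G}(h_\xi m_\xi)\big|_{X_e}\,d\nu(\xi).
\]
Subdividing cylinders, we conclude that $\lambda_t\to\lambda\ne0$ weakly. By invariance, the natural extensions converge as well, and so do the induced measures on the suspension.

\emph{Step 2: negligible orbits.} The pairs $(n,\omega)$ for which $n$ is not the least $\sigma$-period of $\omega$ number $O(t\e^{\delta_\Gamma t/2})$. This is $o(E(t))$ by Lemma \ref{lem:coding}.

Since $Z$ is a proper closed set, some word $w_0$ occurs in no code of an orbit contained in $Z$. Let $Y_k$ be the union of the cylinders of length $k$ whose word does not contain $w_0$. Each word has an extension by boundedly many letters that contains $w_0$. By \eqref{eq:harm}, this extension carries a fixed proportion of the $m_\xi$-measure of the cylinder. So $m_\xi(Y_k\times\{e\})\to0$, uniformly in $\xi$. Apply \eqref{eq:cumul} to the indicator function of $Y_k\times\{e\}$, with one point $p$ in each set $[i]\times\{g\}$, and let $k\to\infty$. For each $g\in G$, we find that
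\begin{equation}\label{eq:rare}
\#\{w:\Psi(w)=g,\ \tau(w)\le t,\ w\text{ does not contain }w_0\}=o(E(t)).
\end{equation}
So the orbits coded into $Z$ contribute $o(1)$ to $\lambda_t$.

Now consider the closed geodesics counted by $\pi_N(t)$ that lie in $Z$. Their total length is at most a constant times the number of $\gamma\in N$ with $\ell(\gamma)\le t$ whose axis projects into $Z$ and meets a fixed ball about $o$. Coding along the axis writes each such $\gamma$ as in \eqref{eq:onto}, with $w$ not containing $w_0$. So this total length is $o(E(t))$ by \eqref{eq:rare}.

\emph{Step 3: closed geodesics.} Outside $Z$, the map $\Pi$ gives a length-preserving bijection between primitive closed orbits. The orbit with period word $w$ has the conjugacy class of $\gamma(w)$. Take the sum of the length measures of the geodesics counted by $\pi_N(t)$, and divide it by $E(t)$. By Steps 1 and 2, this measure converges weakly to a non-zero finite measure on $\Omega$.

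In particular, the total length of these geodesics is asymptotic to a positive multiple of $E(t)$. For each $\epsilon>0$, those of length at most $(1-\epsilon)t$ are negligible. So $\pi_N(t)$ is asymptotic to the same multiple of $E(t)/t$.

\emph{Step 4: orbit points.} Let $\mathcal C_t$ be the measure on the space of oriented geodesics of $\widetilde M$ which puts mass $1/E(t)$ at $A_\gamma$ for each non-trivial $\gamma\in N$ with $\ell(\gamma)\le t$. On a compact set, the proper powers in $\Gamma$ contribute $O(t\e^{\delta_\Gamma t/2}/E(t))=o(1)$. Lifting the convergence in Step 3 to $T^1\widetilde M$, we see that $\mathcal C_t$ converges vaguely to a non-zero measure $\mathcal C$.

For a geodesic $A$ put
\[
b(A):=\lim_{r\to\infty}\big(d(o,A(r))+d(o,A(-r))-2r\big).
\]
This is a continuous function of $A$. If $A_\gamma$ stays in a compact set and $\ell(\gamma)\to\infty$, then the midpoint of $[o,\gamma o]$ approaches $A_\gamma$. Hence $d(o,\gamma o)=\ell(\gamma)+b(A_\gamma)+o(1)$. Let $\phi\ge0$ be continuous with compact support. Splitting $\phi$ into pieces on whose supports $b$ is almost constant, we obtain
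\begin{equation}\label{eq:axes}
\frac1{E(t)}\sum_{\gamma\in N\setminus\{1\},\ d(o,\gamma o)\le t}\phi(A_\gamma)\longrightarrow\int\phi\,\e^{-\delta b}\,d\mathcal C .
\end{equation}

It remains to bound the contribution of distant axes. Suppose that $r\le d(o,A_\gamma)<r+1$ and $d(o,\gamma o)\le t$. Translation lengths are bounded below, so $\ell(\gamma)\le t-2r+O(1)$. Conjugation by one of $O(\e^{\delta_\Gamma r})$ elements of $\Gamma$ turns $\gamma$ into an element of $N$ whose axis meets a fixed ball about $o$. So the number of such $\gamma\in N$ is at most a constant times
\[
\e^{\delta_\Gamma r}E(t-2r)\le\e^{(\delta_\Gamma-2\delta)r}(1+2r)^{3/2}E(t).
\]
Since $2\delta>\delta_\Gamma$, the factors in front of $E(t)$ are summable over $r\in\N$. Hence \eqref{eq:axes} holds with $\phi=1$, and the limit $c_o$ is finite and positive. In particular $\delta=\delta_N$, and both assertions of the theorem follow.
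\end{proof}

\end{document}
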